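# Soliton resolution without symmetry for the damped Klein–Gordon equation with generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution, in continuous time and for arbitrary finite-energy data, for the damped Klein–Gordon equation in dimensions two and three with a generic subcritical focusing nonlinearity $f(u)$. No symmetry, smallness, boundedness or nondegeneracy is assumed. The key result is that, for generic $f$, the energies of non-congruent stationary solutions are linearly independent over $\mathbb Q$.

## 1. Introduction

Let $d\in\{2,3\}$ and $\alpha>0$. We consider real solutions of
$$
u_{tt}+2\alpha u_t-\Delta u+u=f(u),\qquad (u,u_t)\in H^1(\mathbb R^d)\times L^2(\mathbb R^d),\tag{1.1}
$$
with $f$ odd. Put $F(s)=\int_0^sf$ and
$$
S_f(u)=\tfrac12\|u\|_{H^1}^2-\int F(u),\qquad E(t)=S_f(u(t))+\tfrac12\|u_t(t)\|_2^2 .
$$
Then $E'=-2\alpha\|u_t\|_2^2$.

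A *soliton* is any nonzero $H^1$ solution of $-\Delta W+W=f(W)$. Two solitons are *congruent* if they lie in the same orbit of the symmetry group $\Gamma=\{\pm1\}\times\mathrm{Isom}(\mathbb R^d)$. The soliton resolution conjecture predicts that every global solution splits, as $t\to\infty$, into a fixed collection of solitons, modulated by the symmetries and moving apart.

### Previous results

For $f(u)=|u|^{p-1}u$, and in some cases for more general $f$, the following is known.

- Feireisl [F] and Li–Zhao [LZ] proved that a *bounded* global solution splits into solitons along a subsequence of any sequence of times. The solitons, and even their number, may depend on the subsequence.
- Resolution in continuous time holds for radial solutions (Burq–Raugel–Schlag [BRS]) and in dimension one (Côte–Martel–Yuan [CMY]).
- Without symmetry, convergence along a sequence has been upgraded to continuous time for two ground states [CMYZ], and for one soliton that is nondegenerate or degenerate in the simplest way [CY].
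- Côte–Du [CD] constructed symmetric multi-solitons. Ishizuka classified solutions made of three or four ground states (see [I1]). In the plane he excluded those with one ground state of one sign and at least six of the other [I2]. Both [I1] and [I2] assume resolution in continuous time.

The general case is obstructed by the excited states. They are unclassified, need not have any symmetry [AMPW], and are not known to be isolated modulo $\Gamma$. Côte and Yuan [CY] wrote that a complete description "seems out of reach". They also noted that global solutions are not known to be bounded when $p>d/(d-2)$.

### New results

Call an odd function $f\in C^1(\mathbb R)$ with $f'(0)=0$ *admissible* if:

- **(A1)** $|f'(s)|\le C(1+|s|^{p-1})$ for some $1<p<\infty$, with $p<5$ if $d=3$;
- **(A2)** $sf(s)-\theta F(s)\ge-\kappa s^2$ for some $\theta>2$ and $0\le\kappa<\theta/2-1$.

For $1\le k\le\infty$, let $\mathcal F^k$ be the set of admissible $C^k$ functions, with the metric
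$$
\sum_{j=1}^k2^{-j}\min\big(1,\|f^{(j)}-\tilde f^{(j)}\|_{L^\infty(\mathbb R)}\big).
$$
It is open in the complete metric space of odd $C^k$ functions with $f'(0)=0$, so it is a Baire space. Every subcritical power lies in $\mathcal F^1$, and $u^3\in\mathcal F^\infty$.

**Theorem 1 (soliton resolution).** *Let $d\in\{2,3\}$ and $1\le k\le\infty$. There is a dense $G_\delta$ set $\mathcal R\subset\mathcal F^k$ with the following property. Let $f\in\mathcal R$ and $\alpha>0$, and let $u$ be any solution of (1.1) that does not blow up in finite positive time. Then there are an integer $J\ge0$, fixed solitons $W_1,\dots,W_J$, and smooth paths $z_j(t)\in\mathbb R^d$, $R_j(t)\in SO(d)$ such that, as $t\to\infty$,*
$$
\Big\|u(t)-\sum_{j=1}^JW_j\big(R_j(t)(\cdot-z_j(t))\big)\Big\|_{H^1}+\|u_t(t)\|_2\to0,
$$
$$
|z_i(t)-z_j(t)|\to\infty\quad(i\ne j),\qquad |\dot z_j(t)|+|\dot R_j(t)|\to0 .
$$

In particular, for $f\in\mathcal R$ the sequential definition of a multi-soliton in [CD] agrees with the continuous-time definition in [I1, I2]. The set $\mathcal R$ is defined by an elliptic property.

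**Theorem 2 (independence of energies).** *Let $\mathcal R$ be the set of $f\in\mathcal F^k$ such that $S_f(W_1),\dots,S_f(W_n)$ are linearly independent over $\mathbb Q$ whenever $W_1,\dots,W_n$ are pairwise non-congruent solitons. Then $\mathcal R$ is a dense $G_\delta$ in $\mathcal F^k$.*

The difficulty is that we may perturb only a function of one variable. Transversality then gives information only about the distribution functions of the $|W_i|$. The next theorem shows that this information suffices when $f$ is nowhere smooth.

**Theorem 3 (rigidity).** *Let $f\in\mathcal F^2$, and let $W_1,\dots,W_n$ be pairwise non-congruent solitons. Let $I_0\subset(0,\min_i\|W_i\|_\infty)$ be a nonempty open interval such that $f$ is not $C^\infty$ on any nonempty open subinterval of $I_0$. If $m_i\in\mathbb R$ and*
$$
\sum_im_i\int_{\mathbb R^d}\Theta(|W_i|)\,dx=0\qquad\text{for all }\Theta\in C_c^\infty(I_0),\tag{1.2}
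$$
*then all $m_i$ vanish.*

We also prove that global solutions are bounded for *every* admissible $f$ (Proposition 9). This includes the pure powers $3<p<5$ in dimension three.

**Scope.** We do not decide whether the pure power itself belongs to $\mathcal R$. The cubic can, however, be moved into $\mathcal R$ by an arbitrarily $C^\infty$-small change on an arbitrarily short interval of values of $|u|$; see the end of Section 3. We do not claim that the rotations $R_j(t)$ converge.

### Standard facts

For admissible $f$ and every $\varepsilon>0$,
$$
|f'(s)|\le\varepsilon+C_\varepsilon|s|^{p-1}.\tag{1.3}
$$
By the Sobolev inequality, elliptic regularity and comparison, each soliton satisfies $\|W\|_{H^1}\ge c_f>0$, $W\in H^2\cap C^2$ and $|W(x)|\le C_We^{-|x|/2}$. If $f\in C^2$, then $W\in C^{3,\beta}$ for $0<\beta<1$.

If $\gamma_n\to\infty$ in $\Gamma$, then $\gamma_nW\rightharpoonup0$ in $L^2$. Hence the stabilizer of $W$ is compact and its orbit is closed in $L^2$.

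## 2. Proof of Theorem 3

We treat the value of $|W_i|$ as a time variable and the nonlinearity as a control acting on the level sets. Roughness of the control forces a single identity to generate many others. This is similar in spirit to Norris's lemma in stochastic analysis. We then recover the level sets from their differential invariants, as in Cartan's equivalence method.

Suppose the theorem fails. Discarding terms, we may assume that $n\ge1$ and that every $m_i\ne0$.

### 2.1. The evolution of level sets

Let $v$ be the function on the disjoint union of $n$ copies of $\mathbb R^d$ that equals $|W_i|$ on the $i$-th copy. We write $D$ for the Euclidean gradient. Where $v>0$,
$$
\Delta_{\mathbb R^d}v=V'(v),\qquad V(s)=s^2/2-F(s).
$$
The positive critical values of $v$ form a closed subset of $(0,\infty)$. This set is null by Sard's theorem, since $W_i\in C^3$. Choose an open interval $I\Subset I_0$ whose closure contains no critical value.

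Fix $s_0\in I$ and put $\Sigma=\{v=s_0\}$. This is a compact hypersurface that meets every copy of $\mathbb R^d$. The flow of $Dv/|Dv|^2$ gives parametrizations
$$
x(\cdot,s):\Sigma\to\{v=s\},\qquad s\in I.
$$
On $\Sigma\times I$ define the classical $P$-function and the *state* $q$ by
$$
P(y,s)=\tfrac12|Dv(x(y,s))|^2-V(s),\qquad q(s)=\big(x(\cdot,s),P(\cdot,s)\big).
$$
We say that $q$ is $C^l$ on an interval if it is $C^l$ there as a map into $C^r(\Sigma)$ for every $r$.

**Lemma 4.** *The level sets are $C^\infty$, and $q$ is $C^1$ on $I$.*

*Proof.* We use the partial hodograph transform, as in [CE]. After a rotation, the level sets are locally graphs $x_d=h(x',s)$ with $h\in C^{3,\beta}$ and $h_s>0$. The equation for $v$ becomes
$$
(1+|D'h|^2)h_{ss}-2h_sD'h\cdot D'h_s+h_s^2\Delta'h+V'(s)h_s^3=0,
$$
where $D'$ and $\Delta'$ act in $x'$. This equation is elliptic and invariant under translations in $x'$. Difference quotients in $x'$ and interior Schauder estimates show, by induction, that all $x'$-derivatives of $h$ belong to $C^{2,\beta}_{\rm loc}$.

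In these coordinates the flow and $P$ are given by
$$
\frac{dx'}{ds}=-\frac{h_sD'h}{1+|D'h|^2},\qquad P=\frac{1+|D'h|^2}{2h_s^2}-V(s).
$$
All $x'$-derivatives of the right sides are $C^1$ in $(x',s)$. The lemma follows from smooth dependence of ODE solutions on initial data. ∎

Let $\nu=Dv/|Dv|$. Let $g$ be the induced metric, $A$ the second fundamental form with shape operator $d\nu$, and $H=\operatorname{tr}A$. For the rest of this section, $d$, $\nabla$ and $\Delta$ applied to functions act on $(\Sigma,g)$ at fixed $s$. Put
$$
G=|\nabla P|^2,\qquad a_\tau(P)=\sqrt{2(P+\tau)} .
$$
Then $|Dv|=a_{V(s)}(P)$ and $|Dv|^{-1}=a_{V(s)}'(P)$. From $v_{\nu\nu}+H|Dv|=V'(v)$ we obtain $\partial_sP=-|Dv|H$. Therefore
$$
\partial_sq=X_{a_{V(s)}}(q),\qquad\text{where}\quad X_a(x,P)=\big(a'(P)\nu,\,-a(P)H\big).\tag{2.1}
$$
The definition of $X_a$ makes sense for any function $a$ that is smooth near the range of $P$.

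A *local quantity* $B$ assigns to each state $q$ (an immersion together with a function) a function $B[q]$ on $\Sigma$, given by a smooth function of a finite jet of $q$. Let $X_aB$ be its derivative in the direction $X_a(q)$. By the chain rule, this is a finite sum
$$
X_aB=\sum_ja^{(j)}(P)B_j,\tag{2.2}
$$
where the $B_j$ are local quantities independent of $a$.

Under a normal variation with speed $\phi$, the metric varies by $2\phi A$, the area element by $\phi H$ times itself, and $H$ by $-\Delta\phi-|A|^2\phi$. Hence
$$
\begin{aligned}
X_aP&=-aH,\qquad X_ag=2a'A,\\
X_aH&=-a'''G-a''\Delta P-a'|A|^2,\\
X_aG&=-2a'\big(A(\nabla P,\nabla P)+HG\big)-2a\langle\nabla P,\nabla H\rangle .
\end{aligned}\tag{2.3}
$$

Let $\mu_s$ be the signed measure on $\Sigma$ that equals $m_i$ times the area measure of $x(\cdot,s)$ in the $i$-th copy. Let $\Sigma^\pm$ be the part of $\Sigma$ where $\pm m_i>0$.

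### 2.2. Using roughness

**Lemma 5.** *Let $I'\subset I$ be an open interval. Let $\ell_s$ be one of the functionals*
$$
\ell_s(B)=\int_\Sigma B[q(s)]\,d\mu_s,\qquad \ell_s(B)=B[q(s)](y)-B[q(s)](y'),
$$
*where $y,y'\in\Sigma$ are fixed. Given local quantities $B_0,\dots,B_r$, put*
$$
\Lambda_s(a)=\ell_s\Big(\sum_ja^{(j)}(P)B_j\Big).
$$
*If $\Lambda_s(a_{V(s)})=0$ for all $s\in I'$, then $\Lambda_s(a)=0$ for all $s\in I'$ and all $a\in C^\infty(\mathbb R)$.*

*Proof.* Define $\Psi_j(s,\tau)=\partial_\tau^j\Lambda_s(a_\tau)$ near the graph $\tau=V(s)$. It depends on $s$ only through $q(s)$, so it is $C^l$ wherever $q$ is $C^l$.

We show by induction on $j$ that $\Psi_j(s,V(s))=0$ on $I'$. The case $j=0$ is the hypothesis. Suppose the claim holds for $j$ but fails for $j+1$. Then $\partial_\tau\Psi_j(s,V(s))\ne0$ on some open interval $I''\subset I'$.

If $q$ is $C^l$ on $I''$, with $l\ge1$, the implicit function theorem shows that $V$ is $C^l$ on $I''$. Equation (2.1) then shows that $q$ is $C^{l+1}$ on $I''$. Starting from Lemma 4, we obtain $V\in C^\infty(I'')$. This contradicts the hypothesis on $f$ and completes the induction.

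Now fix $s$. Choose a nondegenerate compact interval $K\subset(-V(s),\infty)$ containing the range of $P(\cdot,s)$. The linear functional $\Lambda_s$ is continuous on $C^r(K)$, and we have shown that it annihilates $(P+V(s))^{1/2-j}$ for every $j\ge0$. These functions span a dense subspace of $C^r(K)$, by the Weierstrass theorem in the variable $(P+V(s))^{-1}$. ∎

The second choice of $\ell_s$ gives a pointwise statement.

**Lemma 6.** *Suppose $P(y,s)=P(y',s)$ for all $s$ in an open interval $I'\subset I$. Then each of*
$$
H,\qquad G,\qquad \Delta P,\qquad |A|^2,\qquad A(\nabla P,\nabla P)\tag{2.4}
$$
*takes the same value at $(y,s)$ and $(y',s)$ for all $s\in I'$.*

*Proof.* Suppose a local quantity $B$ agrees at $y$ and $y'$ throughout $I'$. Differentiating in $s$ and applying Lemma 5, we find that $X_aB$ agrees for every $a$. The derivatives of $a$ at the common value of $P$ are arbitrary, so each coefficient $B_j$ in (2.2) agrees. Apply this successively to $B=P,H,G$ and use (2.3). ∎

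The first choice of $\ell_s$ lets us compare $\Sigma^+$ with $\Sigma^-$. For $t\in\mathbb R$ put $G_t=|\nabla(P+tH)|^2$.

**Lemma 7.** *For all $s\in I$ and $t\in\mathbb R$, the sets $\Sigma^+$ and $\Sigma^-$ have the same image under the map $(P,H,G_t)(\cdot,s)$.*

*Proof.* Let $\mathcal V$ be the vector space of local quantities $B$ with $\int B\,d\mu_s=0$ for all $s\in I$. Differentiation in $s$ and Lemma 5 give
$$
B\in\mathcal V\quad\Longrightarrow\quad X_aB+a'(P)HB\in\mathcal V\quad\text{for every }a\in C^\infty(\mathbb R).\tag{2.5}
$$
By (1.2) and the coarea formula, $\int a_{V(s)}'(P)\,d\mu_s=0$ on $I$. By Lemma 5, $b(P)\in\mathcal V$ for every smooth $b$.

Take $a\equiv1$ in (2.5). The field $X_1=(0,-H)$ fixes the hypersurface, and $\mathcal V$ is invariant under it. Applying it repeatedly gives $b(P)H^j\in\mathcal V$ for all smooth $b$ and all $j\ge0$.

Next we show by induction on $l$ that $b(P)H^jG^l\in\mathcal V$ for all $b$ and $j$. Assume this for $l$, and apply (2.5) with
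$$
a(P)=e^{\xi P},\qquad B=e^{-\xi P}b(P)H^{j+1}G^l,\qquad \xi\in\mathbb R .
$$
The exponentials cancel. By (2.3), the result is a polynomial in $\xi$ whose $\xi^3$ coefficient is $-(j+1)b(P)H^jG^{l+1}$. This coefficient lies in $\mathcal V$, which completes the induction.

In particular, $B=\Pi(P,H,G)\in\mathcal V$ for every polynomial $\Pi$. The flow of $X_1$ is $(x,P)\mapsto(x,P-tH)$. Taylor's formula, which terminates here, gives
$$
\Pi(P+tH,H,G_t)=\sum_j\frac{(-t)^j}{j!}X_1^jB\in\mathcal V .
$$
Thus every polynomial in $(P,H,G_t)$ lies in $\mathcal V$. By the Weierstrass theorem, the positive and negative parts of $\mu_s$ have the same push-forward under $(P,H,G_t)$. The supports of these push-forwards are the two images in the statement. ∎

In particular, both $\Sigma^+$ and $\Sigma^-$ are nonempty.

### 2.3. Reconstructing a piece of a level set

We claim:

> **(∗)** For some $s\in I$, there is an isometry from a nonempty open subset of $\Sigma^+$ onto an open subset of $\Sigma^-$ that preserves $A$ and $P$.

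We will use the following elementary fact: if finitely many relatively closed sets cover a nonempty open set, then one of them has nonempty interior. There are three cases.

**Case A: $dP\wedge dH\ne0$ somewhere on $\Sigma\times I$.** Here $d=3$.

By Sard's theorem, for some $s_1$ the map $(P,H)(\cdot,s_1)$ has a regular value $c$ in its image. Let $\pi=(P,H,s)$. Since $\Sigma$ is compact, the preimage under $\pi$ of a small ball $O$ around $(c,s_1)$ consists of finitely many sheets. Each is mapped $C^1$-diffeomorphically onto $O$.

By Lemma 7 there are sheets of both signs. Fix a positive one. For each point of $O$ and each $t$, some negative sheet has the same value of $G_t$ over that point. There are finitely many sheets, so for each point one sheet works for three values of $t$. That sheet then has the same values of
$$
|\nabla P|^2,\qquad\langle\nabla P,\nabla H\rangle,\qquad|\nabla H|^2 .
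$$
By the elementary fact, one negative sheet has this property over a nonempty open set $O'\subset O$.

Identifying the two sheets over $O'$ by means of $\pi$ gives a $C^1$ map $(y,s)\mapsto(\psi_s(y),s)$. Each $\psi_s$ is smooth and preserves $P$ and $H$. It is an isometry, because the three displayed functions are the entries of the inverse metric in the coordinates $(P,H)$.

Consequently $\psi_s$ preserves $G$ and $\Delta P$. By the Theorema Egregium it preserves the Gauss curvature $K$, and hence $|A|^2=H^2-2K$. By (2.1) and (2.3), it therefore preserves $\partial_sP$ and $\partial_sH$. Differentiating
$$
(P,H)(\psi_s(y),s)=(P,H)(y,s)
$$
in $s$ now gives $\partial_s\psi_s=0$. Finally, differentiate $\psi_s^*g=g$ in $s$. Since $\partial_sg=2a_{V(s)}'(P)A$, we get $\psi_s^*A=A$. This proves (∗).

**Case B: $dP\wedge dH\equiv0$ on $\Sigma\times I$, but $dP\not\equiv0$.**

Choose $s_1$ and a regular value $c$ in the image of $P(\cdot,s_1)$. Over a small rectangle $O$ around $(c,s_1)$, the map $\pi=(P,s)$ is a proper submersion, hence a trivial fibration. Call the finitely many components of $\pi^{-1}(O)$ sheets. The fibres of a sheet are points if $d=2$ and circles if $d=3$.

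The function $H$ is constant on these fibres. So on each sheet $H=\eta(P,s)$ for some $\eta\in C^1(O)$. By Lemma 7 and the elementary fact, a positive sheet and a negative sheet have the same function $\eta$ on a nonempty open set $O'\subset O$.

Take any two points $(y,s_2)$, $(y',s_2)$ in the union of these sheets, lying over the same point of $O'$. Near $s_2$, both $P(y,\cdot)$ and $P(y',\cdot)$ solve
$$
\partial_sP=-a_{V(s)}(P)\,\eta(P,s)
$$
with the same initial value. They coincide near $s_2$, so Lemma 6 applies. Thus, at a fixed level $s_2$ and over $O'$, the quantities (2.4) are functions of $P$ alone, and they are the same functions on the two sheets.

If $d=2$, the metric is $dP^2/G$ and the curvature is $H$, so (∗) follows.

If $d=3$, define $r=r(P)$ on both sheets by $r'=G^{-1/2}$, with $r=0$ at a chosen value of $P$. Then $|\nabla r|=1$. Let $\vartheta$ be arclength along $\{r=0\}$, extended as a constant along the gradient lines of $r$. In these local coordinates,
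$$
g=dr^2+\rho^2d\vartheta^2,\qquad \rho|_{r=0}=1,\qquad \partial_r\log\rho=\Delta r=r'\Delta P+r''G .
$$
So $\rho$ is the same function of $r$ on both sheets. In the associated orthonormal frame,
$$
A_{11}=\frac{A(\nabla P,\nabla P)}{G},\qquad A_{22}=H-A_{11},\qquad 2A_{12}^2=|A|^2-A_{11}^2-A_{22}^2 .
$$
These too are the same functions of $r$ on both sheets. Restrict to an $r$-interval on which $A_{12}$ vanishes either identically or nowhere. Replacing $\vartheta$ by $-\vartheta$ on one sheet if necessary, we obtain (∗).

**Case C: $dP\equiv0$ on $\Sigma\times I$.**

On each component of $\Sigma$, the function $P$ depends only on $s$. By Lemma 7 and the elementary fact, a positive component and a negative component have the same $P$ on an interval of levels. By Lemma 6, at those levels $H$ and $|A|^2$ are constant on the union of the two components.

The components are therefore circles if $d=2$. If $d=3$ they are closed surfaces of constant Gauss curvature, hence spheres by Liebmann's theorem. They have the same $H$, so (∗) holds.

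### 2.4. Conclusion

By (∗) and the fundamental theorem of curves and surfaces, a Euclidean isometry $T$ maps a piece of $\{|W_i|=s\}$ onto a piece of $\{|W_j|=s\}$, for some $i,j$ with $m_i>0>m_j$. It preserves $\nu$ and $P$, and hence $|Dv|$.

For a suitable sign, $w=W_i\pm W_j\circ T$ therefore vanishes together with its gradient on a piece of smooth hypersurface. Since $f$ is odd, $|\Delta_{\mathbb R^d}w|\le C|w|$ on $\mathbb R^d$.

In a small ball, replace $w$ by zero on one side of the hypersurface. The resulting $H^2$ function satisfies the same inequality and vanishes on an open set. By unique continuation it vanishes in the ball. Thus $w$ vanishes on an open set, and unique continuation gives $w\equiv0$.

So $W_i$ and $W_j$ are congruent, although $i\ne j$. This contradiction proves Theorem 3. ∎

## 3. Proof of Theorem 2

For an integer $N\ge1$, let $\mathcal S_N(f)$ be the set of solitons satisfying
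$$
|W(x)|\le Ne^{-|x|/2},\qquad \|W\|_2\ge1/N .
$$
Suppose $f_l\to f$ in $\mathcal F^1$ and $W_l\in\mathcal S_N(f_l)$. The equation bounds $W_l$ in $H^2$. By the uniform decay, a subsequence converges in $L^2\cap L^\infty$. Using the equation again, it converges in $H^2$ to an element of $\mathcal S_N(f)$.

Fix $m=(m_1,\dots,m_n)\in(\mathbb Z\setminus\{0\})^n$, with $n\ge1$. Consider tuples satisfying
$$
W_i\in\mathcal S_N(f),\qquad\sum_im_iS_f(W_i)=0.\tag{3.1}
$$
Define two kinds of subsets of $\mathcal F^1$.

- $\mathcal B_{m,N}$ is the set of $f$ admitting a tuple (3.1) with $\inf_{\gamma\in\Gamma}\|W_i-\gamma W_j\|_2\ge1/N$ for all $i\ne j$.
- For even $\Theta\in C_c^\infty(\mathbb R\setminus\{0\})$, $\mathcal C_{m,N,\Theta}$ is the set of $f$ admitting a tuple (3.1) with $\big|\sum_im_i\int\Theta(W_i)\big|\ge1/N$.

By the compactness just proved, all these sets are closed. Moreover,
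$$
\mathcal R=\mathcal F^k\setminus\bigcup_{m,N}\mathcal B_{m,N}.
$$
So $\mathcal R$ is a $G_\delta$. It remains to show that each $\mathcal B_{m,N}\cap\mathcal F^k$ has empty interior in $\mathcal F^k$.

**Lemma 8.** *If $f\in\mathcal F^\infty$, then $f_\lambda=f+\lambda\Theta'$ lies outside $\mathcal C_{m,N,\Theta}$ for almost every small $\lambda$.*

*Proof.* For $U=(u_1,\dots,u_n)\in(H^2)^n$, put
$$
\Phi(\lambda,U)=\sum_im_iS_{f_\lambda}(u_i),\qquad \mathcal E(\lambda,U)=\big(-\Delta u_i+u_i-f_\lambda(u_i)\big)_i\in(L^2)^n .
$$
These maps are smooth, since $H^2\subset L^\infty$. Also $\partial_\lambda\Phi=-\sum_im_i\int\Theta(u_i)$. It suffices to show that
$$
Z=\{(\lambda,U):\ \mathcal E=0,\ \Phi=0,\ \partial_\lambda\Phi\ne0\}
$$
projects onto a null set of values of $\lambda$. By separability, we may work near one point $(\lambda_0,U_0)\in Z$.

The operator $\partial_U\mathcal E(\lambda_0,U_0)$ is self-adjoint and Fredholm, being a relatively compact perturbation of $1-\Delta$. Let $K$ be its kernel. Lyapunov–Schmidt reduction gives a smooth map $U(\lambda,\xi)$, with $\xi\in K$ small, such that every nearby zero of $\mathcal E$ has the form $(\lambda,U(\lambda,\xi))$. Put
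$$
\phi(\lambda,\xi)=\Phi(\lambda,U(\lambda,\xi)).
$$
At zeros of $\mathcal E$ we have $\partial_U\Phi=0$. Hence, at points of $Z$,
$$
\phi=0,\qquad\partial_\xi\phi=0,\qquad\partial_\lambda\phi\ne0 .
$$
Locally, $\{\phi=0\}$ is therefore a smooth graph $\lambda=L(\xi)$, and the values of $\lambda$ coming from $Z$ are critical values of $L$. Since $K$ is finite-dimensional, they form a null set by Sard's theorem. ∎

The space $\mathcal F^\infty$ is dense in $\mathcal F^k$ for finite $k$. To see this, mollify using a partition of unity, take the odd part, and subtract a small linear function.

**The case $2\le k<\infty$.** By density and Lemma 8, each $\mathcal C_{m,N,\Theta}\cap\mathcal F^k$ is nowhere dense in $\mathcal F^k$.

For a nondegenerate compact interval in $(0,\infty)$ with rational endpoints, consider the set of $f$ for which $f^{(k)}$ is $N$-Lipschitz on that interval. This set is closed. It has empty interior, because we can add a small odd compactly supported $C^k$ function whose $k$-th derivative is not Lipschitz there.

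Let $\Theta$ run through a countable family that determines Radon measures on $(0,\infty)$. By Baire's theorem, there is a dense set of $f\in\mathcal F^k$ that avoid all the sets $\mathcal C_{m,N,\Theta}$ and are not $C^\infty$ on any subinterval of $(0,\infty)$.

For such an $f$, every integer relation $\sum_im_iS_f(W_i)=0$ implies (1.2). By Theorem 3, $f$ belongs to no $\mathcal B_{m,N}$. Thus these sets have empty interior in $\mathcal F^k$.

**The case $k=1$.** This follows from the case $k=2$, since the inclusion $\mathcal F^2\subset\mathcal F^1$ is continuous with dense image.

**The case $k=\infty$.** A nonempty open subset of $\mathcal F^\infty$ contains $O\cap\mathcal F^\infty$ for some nonempty open set $O\subset\mathcal F^l$ with $2\le l<\infty$. We have shown that $O\setminus\mathcal B_{m,N}$ is nonempty. It is open in $\mathcal F^l$, so it contains a smooth function. This completes the proof of Theorem 2. ∎

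**Localized perturbations.** Fix $0<a<b<1$. Consider only $f=u^3+\varphi$, where $\varphi$ is small, odd, and supported in $\{a\le|u|\le b\}$. Then $f(s)<s$ on $(0,1)$, so every soliton has $\|W\|_\infty\ge1$ by the maximum principle. The proof above applies within this class, with $I_0=(a,b)$ and with $\Theta$ supported in $\pm I_0$. Hence $u^3+\varphi\in\mathcal R$ for a dense $G_\delta$ set of small smooth $\varphi$ of this kind.

## 4. The dynamics

We use the standard subcritical local theory (cf. [BRS, Theorem 2.3]). Equation (1.1) is locally well posed in $H^1\times L^2$, and the energy identity holds. Data of norm at most $M$ give a solution of norm at most $C(M)$ on a time interval of length $\tau(M)>0$.

Only (A1) is needed for this. If $d=2$, the map $f:H^1\to L^2$ is Lipschitz on bounded sets. If $d=3$, one may take $3<p<5$ and run the contraction argument with the Strichartz norm $L_t^{2p/(p-3)}L_x^{2p}$.

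For bounded solutions, the decomposition below is that of [F, LZ]. We include a short proof, which also gives boundedness.

**Proposition 9.** *Let $f$ be admissible and let $u$ be a solution on $[0,\infty)$. Then $(u,u_t)$ is bounded in $H^1\times L^2$, the limit $E_\infty=\lim E(t)$ is finite, and $\|u_t(t)\|_2\to0$. Every sequence $t_n\to\infty$ has a subsequence along which*
$$
\Big\|u(t_n)-\sum_{j=1}^JW_j(\cdot-x_{j,n})\Big\|_{H^1}\to0,\qquad|x_{i,n}-x_{j,n}|\to\infty\quad(i\ne j),
$$
*for some $J\ge0$ and some solitons satisfying $\sum_jS_f(W_j)=E_\infty$.*

*Proof.* Put
$$
\mathcal N=\|u\|_{H^1}^2+\|u_t\|_2^2,\qquad y=\tfrac12\|u\|_2^2,\qquad c=\theta/2-1-\kappa>0 .
$$
The equation gives
$$
y''+2\alpha y'=\|u_t\|_2^2-\|u\|_{H^1}^2+\int uf(u).\tag{4.1}
$$

**Step 1: $\int_0^\infty\|u_t\|_2^2\,dt<\infty$ and $\liminf_{t\to\infty}\mathcal N<\infty$.**

We use Levine's concavity argument [Le]. Put
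$$
Y=y+2\alpha\int_0^ty,\qquad Z=\|u_t\|_2^2+2\alpha\int_0^t\|u_t\|_2^2 .
$$
From (4.1), (A2) and the energy identity,
$$
Y''\ge(1+\theta/2)Z+c\|u\|_{H^1}^2-\theta E(0).
$$
By the Cauchy–Schwarz inequality, $(Y'-2\alpha y(0))^2\le2YZ$.

Suppose that $Z+\|u\|_{H^1}^2\to\infty$, and fix $2<b<1+\theta/2$. For large $t$ we have $Y''\ge bZ+1$. Hence $Y'\to\infty$, and eventually $YY''\ge(1+\varepsilon)(Y')^2$ for some $\varepsilon>0$. Then $Y^{-\varepsilon}$ is positive, concave and strictly decreasing on a half-line, which is impossible. So $\liminf(Z+\|u\|_{H^1}^2)<\infty$. This proves both assertions and shows that $E_\infty$ is finite.

**Step 2: sequences on which $\mathcal N$ is bounded.**

Let $t_n\to\infty$ with $\mathcal N(t_n)$ bounded, and put $u_n=u(t_n)$. By the local theory, $\mathcal N$ is uniformly bounded on $[t_n,t_n+\tau]$ for some $\tau>0$. By Step 1, $\|u(t)-u_n\|_2\to0$ uniformly on these intervals.

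By (A1) and interpolation, the maps
$$
u\mapsto f(u)\in H^{-1},\qquad u\mapsto\int F(u),\qquad (u,w)\mapsto\int f(u)w
$$
are uniformly continuous for the $L^2$ distance on bounded subsets of $H^1$. Since $\mathcal N=2E+2\int F(u)$, it follows that $\mathcal N(t)-\mathcal N(t_n)\to0$ uniformly on the same intervals.

Choose $0\le\chi\in C_c^\infty(0,\tau)$ with $\int\chi=1$, and put
$$
v_n=\int\chi(t-t_n)u(t)\,dt,\qquad b_n=\int f(u_n)u_n\,dx .
$$
Average (1.1) and (4.1) against $\chi(t-t_n)$. After one integration by parts in time, Step 1 gives
$$
(1-\Delta)v_n-f(u_n)\to0\ \text{ in }H^{-1},\qquad \mathcal N(t_n)=b_n+o(1).
$$
Since $v_n-u_n\to0$ in $L^2$, the first relation gives $S_f'(v_n)\to0$ in $H^{-1}$. It also shows that $\|v_n\|_{H^1}^2$ and $\langle v_n,u_n\rangle_{H^1}$ both equal $b_n+o(1)$. Therefore
$$
\|u_n-v_n\|_{H^1}^2+\|u_t(t_n)\|_2^2=\mathcal N(t_n)-2\langle v_n,u_n\rangle_{H^1}+\|v_n\|_{H^1}^2\to0 .
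$$
In particular, $S_f(v_n)\to E_\infty$. By (A2),
$$
c\|v_n\|_{H^1}^2\le\theta S_f(v_n)-S_f'(v_n)v_n,
$$
and so $\limsup\mathcal N(t_n)\le\theta E_\infty/c$.

**Step 3: boundedness.**

The function $\mathcal N$ is continuous and has finite lower limit. If it were unbounded, it would take some fixed value larger than $\theta E_\infty/c$ along a sequence $t_n\to\infty$. This contradicts Step 2. Hence $\mathcal N$ is bounded, Step 2 applies to every sequence, and $\|u_t(t)\|_2\to0$.

**Step 4: decomposition.**

We apply the usual concentration-compactness argument [Li] to $v_n$. Every weak limit of translates of $v_n$ solves the stationary equation. Passing to subsequences, extract nonzero limits $v_n(\cdot+x_{j,n})\rightharpoonup W_j$ with mutually diverging centres. Put
$$
w_n=\sum_jW_j(\cdot-x_{j,n}),\qquad r_n=v_n-w_n,
$$
and continue as long as some translates of $r_n$ have a nonzero weak limit along a subsequence. At each stage,
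$$
\|v_n\|_{H^1}^2=\sum_j\|W_j\|_{H^1}^2+\|r_n\|_{H^1}^2+o(1).
$$
Since $\|W_j\|_{H^1}\ge c_f$, the process stops. Lions's vanishing lemma then gives $r_n\to0$ in $L^{p+1}$.

Because the centres separate, $S_f'(w_n)\to0$ in $H^{-1}$. Test $S_f'(v_n)-S_f'(w_n)$ against $r_n$ and use (1.3) to get
$$
\|r_n\|_{H^1}^2\le\tfrac12\|r_n\|_2^2+C\|r_n\|_{p+1}^2+o(1).
$$
So $r_n\to0$ in $H^1$, and $E_\infty=\lim S_f(w_n)=\sum_jS_f(W_j)$. ∎

### Proof of Theorem 1

Let $f$ belong to the set $\mathcal R$ of Theorem 2. Every decomposition in Proposition 9 has total energy $E_\infty$. By linear independence over $\mathbb Q$, all these decompositions contain the same congruence classes with the same multiplicities.

List these classes, with multiplicity, by representatives $W_1,\dots,W_J$, choosing equal representatives for equal classes. For $\gamma\in\Gamma$, let $z(\gamma)$ be the image of the origin under its isometry part. Put
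$$
\delta(t)=\inf_{\gamma_1,\dots,\gamma_J\in\Gamma}\bigg(\Big\|u(t)-\sum_j\gamma_jW_j\Big\|_{H^1}+\sum_{i\ne j}\frac1{1+|z(\gamma_i)-z(\gamma_j)|}\bigg).
$$
Every sequence of times tending to infinity has a subsequence along which $\delta\to0$. Hence $\delta(t)\to0$. So there are $\gamma_j(t)\in\Gamma$, with mutually diverging centres, such that
$$
\Big\|u(t)-\sum_j\gamma_j(t)W_j\Big\|_{H^1}\to0.\tag{4.2}
$$

It remains to choose the parameters smoothly. Write $\gamma_{j,n}=\gamma_j(n)$. Since $\|u_t\|_2\to0$,
$$
\sum_i\gamma_{i,n}W_i-\sum_i\gamma_{i,n+1}W_i\to0\quad\text{in }L^2 .
$$
Fix $j$ and apply $\gamma_{j,n}^{-1}$. The first sum converges weakly to $W_j\ne0$.

Any subsequence has a further subsequence along which each $\gamma_{j,n}^{-1}\gamma_{i,n+1}$ either converges or tends to infinity. At most one converges, because the centres separate. At least one converges, because $W_j\ne0$. Its limit maps $W_i$ to $W_j$. Thus $W_i=W_j$, and the limit lies in the stabilizer of $W_j$. Different indices $j$ give different indices $i$, again by separation.

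The stabilizers are compact. We may therefore relabel equal profiles and multiply on the right by stabilizer elements, successively in $n$, to arrange that
$$
\gamma_{j,n}^{-1}\gamma_{j,n+1}\to\mathrm{id}.
$$
For $n\ge n_0$, write this element as $\exp\xi_{j,n}$, with $\xi_{j,n}\to0$ in the Lie algebra of $\Gamma$. Let $\zeta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Define
$$
\tilde\gamma_j(t)=\gamma_{j,n}\exp\big(\zeta(t-n)\xi_{j,n}\big),\qquad n\le t\le n+1 .
$$
These paths are smooth, their centres separate, and $\tilde\gamma_j^{-1}\frac{d}{dt}\tilde\gamma_j\to0$.

Using $\|u_t\|_2\to0$ once more, we get $u(t)-\sum_j\tilde\gamma_j(t)W_j\to0$ in $L^2$. The difference between this superposition and the one in (4.2) is bounded in $H^2$ and tends to zero in $L^2$. It therefore tends to zero in $H^1$, so (4.2) holds with $\tilde\gamma_j$ in place of $\gamma_j$.

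Finally, each path stays in one component of $\Gamma$. Replace $W_j$ by $\gamma_{j,n_0}W_j$ and $\tilde\gamma_j(t)$ by $\tilde\gamma_j(t)\gamma_{j,n_0}^{-1}$. The paths now consist of rotations and translations, which gives the required $R_j(t)$ and $z_j(t)$. ∎
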